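\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hy}{\mathbb{H}^2}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Conformal dimension and canonical splittings of Thurston maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a doubling space of conformal dimension greater than one has a weak tangent containing the product of a Cantor set and an interval. The proof produces a random path whose energy is bounded at all scales. We then study such paths on the sphere of an expanding Thurston map and prove the conjecture of Bonk, Geyer and Pilgrim: apart from quotients of affine torus maps, the conformal dimension of an obstructed map is the critical exponent of its canonical obstruction.
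\end{abstract}

\maketitle
\begin{quote}
\footnotesize{\textsc{Subject classification}: 30L10, 37F20, 28A78, 54F50.}
\end{quote}

\section{Introduction}

In this article we give a topological criterion for conformal dimension one, and we compute the conformal dimension of expanding Thurston maps. The \emph{Ahlfors regular conformal dimension} $\dim_{AR}X$ of a compact metric space $X$ is the infimum of the Hausdorff dimensions of the Ahlfors regular metrics quasisymmetrically equivalent to the given one. It goes back to Pansu \cite{Pa} and, in this form, to Bourdon and Pajot \cite{BP}. It is finite when $X$ is doubling and uniformly perfect. See \cite{MT} for background.

Lower bounds are usually obtained by finding a Cantor set of curves in $X$. Upper bounds require one to deform the metric, and sharp ones are rare. Carrasco Piaggio \cite{Ca2} showed that a linearly connected doubling space has conformal dimension one if each of its annuli can be cut by a bounded number of points. For a hyperbolic group he related this condition to the JSJ splitting. Carrasco and Mackay \cite{CM} went beyond finite cuts for hyperbolic groups, and Park \cite{Pk} did so for Julia sets of postcritically finite hyperbolic rational maps.

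Our first result shows that a Cantor set of curves is always present when the dimension exceeds one. A \emph{weak tangent} of $X$ is a pointed Gromov--Hausdorff limit of spaces $(X,d/r_j,x_j)$ with $r_j>0$ bounded. We call $X$ \emph{quasiselfsimilar} if its balls are uniformly quasisymmetric to subsets of $X$ of diameter bounded from below.

\begin{theorem}[Topological criterion]\label{tA}
Let $X$ be a compact, doubling and uniformly perfect metric space. If $\dim_{AR}X>1$, then some weak tangent of $X$ contains a topological copy of $\{0,1\}^{\mathbb N}\times[0,1]$. If $X$ is moreover quasiselfsimilar, then $X$ itself contains such a copy.
\end{theorem}

In particular, a quasiselfsimilar continuum has conformal dimension one as soon as some countable set meets all of its arcs. This applies to one-ended hyperbolic groups with a finite hierarchy over elementary subgroups ending in elementary and Fuchsian groups, and recovers the upper bound in the classification of \cite{CM}. Theorem \ref{tA} also contains the criterion of \cite{Ca2}, since bounded cuts pass to weak tangents. The converse fails in general, as the product of an interval with a Cantor set of Assouad dimension zero shows.

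The main application of our method is to spheres. A \emph{Thurston map} is an orientation preserving branched covering $f:S^2\to S^2$ of degree at least two whose postcritical set $P$ is finite. If $f$ is expanding, then $S^2$ carries visual metrics, all quasisymmetrically equivalent. They are doubling exactly when $f$ has no periodic critical points \cite{BM}. In that case we write $\dim_{AR}f$ for their conformal dimension.

A simple closed curve in $S^2\setminus P$ is \emph{essential} if it has at least two points of $P$ on each side. A \emph{multicurve} $\Gamma$ is a set of disjoint, pairwise non-isotopic essential curves. All isotopies are relative to $P$. For $p\geq1$ and $c,c'\in\Gamma$, let
$$T_p(\Gamma)_{c,c'}=\sum_{\delta}\deg(f:\delta\to c')^{1-p},$$
where $\delta$ runs over the components of $f^{-1}(c')$ isotopic to $c$. Let $\lambda_p(\Gamma)$ be the spectral radius of this matrix. The multicurve is an \emph{obstruction} if $\lambda_2(\Gamma)\geq1$. Put
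$$Q(\Gamma)=\inf\{p\geq 1:\lambda_p(\Gamma)<1\},\qquad Q(f)=\max\Big\{2,\ \sup_\Gamma Q(\Gamma)\Big\}.$$
Ha\"{\i}ssinsky and Pilgrim \cite{HP1} proved that $\dim_{AR}f\geq Q(f)$. Bonk, Geyer and Pilgrim conjectured that equality holds for obstructed maps; see \cite{Bo,HP1}. The role of the JSJ splitting is played here by the \emph{canonical obstruction} of Pilgrim \cite{Pi}, recalled in Section \ref{split}. The following is our main result.

\begin{theorem}[The dimension of a Thurston map]\label{tB}
Let $f$ be an expanding Thurston map without periodic critical points, whose orbifold does not have signature $(2,2,2,2)$. Then
$$\dim_{AR}f=Q(f).$$
More precisely, either
\begin{itemize}
\item[(i)] $f$ is conjugate to a rational map and $\dim_{AR}f=2$, or
\item[(ii)] the canonical obstruction $\Gamma$ is nonempty and $\dim_{AR}f=Q(\Gamma)$.
\end{itemize}
\end{theorem}

In case (ii) the dimension is thus the largest real root $p$ of the explicit equation $\det(I-T_p(\Gamma))=0$. The excluded maps are quotients of affine maps of a torus, and they have to be left out. If the linear part has irrational real eigenvalues of different moduli, then $Q(f)=2<\dim_{AR}f$.

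The problem studied in \cite{Ca2} is to decide when the conformal and topological dimensions agree. For these spheres the answer is as follows.

\begin{corollary}
For $f$ as in Theorem \ref{tB}, we have $\dim_{AR}f=2$ if and only if $\lambda_2(\Gamma)\leq1$ for the canonical obstruction $\Gamma$ (with $\lambda_2(\emptyset)=0$).
\end{corollary}

Both theorems are proved without constructing any metric. For $p<\dim_{AR}X$ we produce a probability measure on paths with bounded energy at every scale, and then ask where these paths can go. On the sphere of a Thurston map, and for $p>2$, they cannot cross the obstruction. They cannot stay inside one of its complementary pieces either, because the dynamics there is holomorphic. So they wind along the obstruction, and this forces $\lambda_p(\Gamma)\geq 1$.

\begin{remark}
The starting point is the description of $\dim_{AR}$ by combinatorial modulus, due to Keith and Kleiner and to Carrasco Piaggio \cite{Ca1}. Keith and Laakso \cite{KL} found curve families of positive modulus in weak tangents when the dimension is attained, and Proposition \ref{thick} is a substitute that needs no attainment. Related limiting arguments appear in \cite{BK,EB}. The use of nested annuli to show that points are negligible comes from \cite{Ca2,CM}, and the compactness argument for random paths from \cite{AB}. The principle that curves which are thick for an exponent above two cannot cross on a sphere was used by Ha\"{\i}ssinsky and Pilgrim \cite{HP2}, who treated the maps attaining their dimension. For hyperbolic maps, Pilgrim and Thurston \cite{PT} express the dimension of the Julia set through energies of graph maps.
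\end{remark}

\subsection*{Outline of the paper}
In Section \ref{gen} we construct the random paths and prove Theorem \ref{tA}. Section \ref{maps} deals with Thurston maps and uses only Section \ref{constr}. We recall the canonical splitting in Section \ref{split} and lift it to the hyperbolic plane in Section \ref{cover}. The three key estimates are in Section \ref{key}. We deduce Theorem \ref{tB} in Section \ref{proof} and give an example in Section \ref{example}.

\section{Thick measures and proof of Theorem \ref{tA}}\label{gen}

Throughout, $1<p<\infty$ and $q=p/(p-1)$. A \emph{path} is a continuous map defined on $[0,1]$, often identified with its image, and an \emph{arc} is an injective path. Paths carry the uniform topology. If $\nu$ is a measure on paths, $\nu[E]$ denotes the measure of the set of paths meeting $E$. The letter $C$ denotes constants that may change from line to line.

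\subsection{Construction of thick measures}\label{constr}

\begin{definition}
A Borel probability measure $\nu$ on the nonconstant paths of a compact metric space $Z$ is \emph{$p$-thick} if
\begin{itemize}
\item[(T1)] there is $C$ such that $\sum_{y\in Y}\nu[B(y,r)]^q\leq C$ for every $r>0$ and every $4r$-separated set $Y\subset Z$, and
\item[(T2)] $\sup_{y\in Z}\nu[B(y,r)]\to0$ as $r\to0$.
\end{itemize}
\end{definition}

A map is \emph{$L$-regular} if it is $L$-Lipschitz and the preimage of every ball of radius $s$ is covered by $L$ balls of radius $Ls$. If $Z$ is doubling, then (T1) extends to every family of balls of equal radius and bounded overlap. It follows that regular self-maps of $Z$ send $p$-thick measures to $p$-thick measures.

Let $X$ be compact, doubling and uniformly perfect. Fix large constants $a,\lambda\geq2$ and maximal $a^{-m}$-separated sets $X_m\subset X$. An \emph{$m$-chain} is a finite sequence of distinct points of $X_m$ in which consecutive points are at distance at most $\lambda a^{-m}$.

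For a ball $B$ of radius $a^{-k}$ and for $m\geq k\geq0$, let $\Mod_p(B,m)$ be the minimum of $\sum\rho(y)^p$ over the functions $\rho:X_m\to[0,\infty)$ whose sum along every $m$-chain from $B$ to $X\setminus2B$ is at least $1$. Chains can be stopped when they first leave $2B$. Hence the optimal $\rho$ vanishes outside $\kappa B$, where $\kappa=\lambda+2$. Let $M_n$ be the supremum of $\Mod_p(B,k+n)$ over all $k$ and $B$. It is finite because $X$ is doubling.

\begin{theorem}[\cite{Ca1}; see also \cite{Mu}]\label{KKC}
The number $\dim_{AR}X$ is the infimum of the exponents $p$ for which $\liminf_nM_n=0$.
\end{theorem}

\begin{proposition}\label{thick}
Let $1<p<\dim_{AR}X$. There is a sequence of balls $B_j\subset X$, of bounded radii $r_j$, such that every subsequence has the following property. If $\varphi_j:(B_j,d/r_j)\to Z$ are $L$-regular maps into a compact metric space, for a fixed $L$, then there is a $p$-thick measure carried by the paths in $\bigcap_J\overline{\bigcup_{j\geq J}\varphi_j(B_j)}$.
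\end{proposition}

\begin{proof}
By Theorem \ref{KKC}, $\liminf M_n>0$. There are therefore integers $n=n_j\to\infty$ such that
\begin{equation}\label{record}
M_m\leq CM_n\quad\text{for all }m\leq n.
\end{equation}
Indeed, if $(M_n)$ is bounded then all large $n$ will do. Otherwise take those $n$ at which a new maximum is reached.

Choose a ball $B'$, of radius $a^{-k}$, with $\Mod_p(B',k+n)\geq M_n/2$, and put $B_j=\kappa B'$. Rescale the metric so that $B'$ has radius $1$. By the minimax theorem there is a probability measure $\mu=\mu_j$ on the $(k+n)$-chains in $B_j$ from $B'$ to $X\setminus 2B'$ such that
$$\sum_y\mu[\{y\}]^q\leq (M_n/2)^{1-q}.$$
These chains have diameter at least $1$ and steps at most $\lambda a^{-n}$.

Let $B$ be a ball of radius $a^{-i}$ with $0\leq i\leq n$. Let $N_B$ be the maximal number of disjoint subchains of the random chain that join $B$ and $X\setminus2B$. If $\rho$ is optimal for $B$, then $N_B$ is at most the sum of $\rho$ along the chain, because the points of a chain are distinct. H\"older's inequality gives
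$$(\Ex N_B)^q\leq M_{n-i}^{q-1}\sum_{y\in\kappa B}\mu[\{y\}]^q.$$
By \eqref{record}, for any family of such balls, possibly of different radii, whose dilates $\kappa B$ overlap at most $m$ times, we obtain
\begin{equation}\label{packing}
\sum_B(\Ex N_B)^q\leq Cm.
\end{equation}
Note that $\mu[B]\leq\Ex N_B$ when $i\geq3$. We draw three consequences, each valid for fixed $i\geq 3$ or $\epsilon>0$ and all large $j$.

(a) We have $\sum_{z\in X_{k+i}}\mu[B(z,a^{-i})]^q\leq C$. This is immediate from \eqref{packing}.

(b) We have $\mu[B(x,a^{-i})]\leq Ci^{-1/q}$ for every $x$. To see this, let $1\leq l\leq i$. A chain that meets $B(x,a^{-i})$ also meets the shell $\{y:|d(x,y)-a^{-l}|\leq\lambda a^{-n}\}$. Cover this shell by boundedly many balls of radius $a^{-l-l_0}$ centered on it. If the constant $l_0$ is large, the $\kappa$-dilates of balls belonging to different shells are disjoint. Each shell has a ball $B$ with $\mu[B]\geq\mu[B(x,a^{-i})]/C$, and we apply \eqref{packing} to these $i$ balls.

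(c) The maximal number of disjoint subchains of diameter at least $\epsilon$ has expectation bounded in terms of $\epsilon$. Indeed, if $4a^{-i}<\epsilon$, this number is at most the sum of $N_B$ over a bounded collection of balls of radius $a^{-i}$ covering $B_j$.

Now embed $Z$ isometrically in a Banach space. Apply $\varphi_j$ to the random chain and join consecutive points by segments. We get a random path in the closed convex hull of $Z$, which is compact. For each $i\geq1$, cut this path into $N_i$ consecutive subpaths of diameter $2^{-i}$, the last one being possibly smaller. By (c), $\sup_j\Ex N_i<\infty$.

Let $s_i$ be an increasing homeomorphism of $[0,1]$ sending the time intervals of these subpaths to intervals of length $1/N_i$. Use $\sum_i2^{-i}s_i$ as the new time parameter. A time interval of length less than $2^{-i}/N_i$ then has image of diameter at most $2^{1-i}$. By Markov's inequality and the Arzel\`a--Ascoli theorem, the laws of these paths are tight. Let $\nu$ be a weak limit.

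The measure $\nu$ is carried by paths in the set of the statement. Their diameters are bounded below, since a chain of diameter $1$ with small steps cannot be covered by $L$ small balls.

Given a small $r$, choose $i$ with $a^{-i}$ comparable to $r$ and such that $\varphi_j$ maps the balls of (a) to sets of diameter less than $r/2$. The preimage of $B(y,3r/2)$ is covered by boundedly many of these balls. If $y$ ranges over a $4r$-separated set, no ball is used twice. So (a) and (b) give the estimates (T1) and (T2) for large $j$. They pass to the limit, because meeting an open ball is an open condition. For $r$ bounded below, (T1) is trivial.
\end{proof}

\subsection{Disjoint arcs}

Let $\nu$ be a measure on the nonconstant paths of a compact metric space $Z$ satisfying (T2). Two $\nu$-random paths may well intersect almost surely. We obtain disjoint ones by switching at the intersections.

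\begin{lemma}\label{family}
There is a family $\cA$ of paths in $Z$, containing an arc, such that:
\begin{itemize}
\item[(A1)] every path contained in a finite union of members of $\cA$ belongs to $\cA$;
\item[(A2)] for every $x\in Z$, the members of $\cA$ that avoid $x$ are dense in $\cA$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\gamma_1,\gamma_2,\dots$ be independent samples of $\nu$, and let $\cA$ consist of the paths contained in a finite union of them. Then $\cA$ contains an arc and satisfies (A1).

Let $\mathcal U$ and $V$ range over countable bases of the path space and of $Z$. Let $E(\mathcal U,m)$ be the set of $m$-tuples of paths whose union contains a path of $\mathcal U$. It is analytic, hence measurable. Let $E(\mathcal U,m,V)$ be the subset of tuples avoiding $V$. Almost surely, $(\gamma_1,\dots,\gamma_m)$ lies in no null set $E(\mathcal U,m)$, and each $E(\mathcal U,m,V)$ of positive measure contains a tuple of our samples. Fix such a sequence of samples.

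If $\cA$ meets $\mathcal U$, then some $E(\mathcal U,m)$ has positive measure. By (T2), so does $E(\mathcal U,m,V)$ for a small $V\ni x$. This gives (A2).
\end{proof}

We use the topological form of Menger's theorem \cite{Wh}. If no single point meets all the paths between two disjoint closed subsets of a compact locally connected metric space, then these subsets are joined by two disjoint paths.

\begin{lemma}\label{double}
Every neighborhood of an arc $\alpha\in\cA$ contains two disjoint arcs of $\cA$.
\end{lemma}

\begin{proof}
Fix $\epsilon>0$ and a large odd integer $N$. Let $u:Z\to[0,N]$ be continuous with $u(\alpha(t))=Nt$, and let $O=\{z:d(z,\alpha(u(z)/N))<\epsilon\}$. The \emph{drop} of a path $R$ is $\max_{s\leq t}(u(R(s))-u(R(t)))$.

For an even $\ell\in[0,N-1]$, an \emph{$\ell$-route} is a path of $\cA$ in $O$ that goes from $\{u<1\}$ to $\{u>N-1\}$, has drop less than $3$, and is split at some time into a \emph{head} and a \emph{tail} such that:
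\begin{itemize}
\item $u<\ell+1$ on the head;
\item $u>\ell-1$ on the tail, and the tail has drop less than $1$.
\end{itemize}
Two routes are \emph{separated} if the head of each is disjoint from the whole of the other. All these conditions are open in $\cA$. We show by induction that there are two separated $\ell$-routes. For $\ell=0$ we let the heads be single points and perturb two copies of $\alpha$ using (A2).

Suppose that the claim holds for $\ell\leq N-3$. By (A2) and compactness there are nonempty finite families $\mathcal R_1,\mathcal R_2$ of $\ell$-routes such that each member of $\mathcal R_1$ is separated from each member of $\mathcal R_2$, and no point lies on all members of $\mathcal R_1$. Let $W$ be the union of all these routes. It is compact and locally connected. Let $K_i$ be the union of the heads in $\mathcal R_i$. Let $K$ be the union, over all the routes, of the terminal subpath that begins when $u$ first equals $\ell+2$. Then $u>\ell+1$ on $K$, so $K_1,K_2,K$ are disjoint.

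Collapse $K_1$ and $K_2$ to two points. In the quotient, no point meets all the paths from this pair to $K$. Menger's theorem gives two disjoint paths, and we choose disjoint open neighborhoods of them. The preimages of these neighborhoods are locally path connected. They therefore contain paths $J_i$ from $K_i$ to $K$, and $K_1\cup J_1$ is disjoint from $K_2\cup J_2$. Shorten $J_i$ so that it meets $K_i\cup K$ only at its endpoints. Then $\ell-1<u\leq\ell+2$ on $J_i$.

Define a new path by following a head in $\mathcal R_i$ up to the start of $J_i$, then $J_i$, and then the rest of one of the terminal subpaths forming $K$. It belongs to $\cA$ and has drop less than $3$. Split it shortly before the end of $J_i$. The result is an $(\ell+2)$-route whose head lies in $(K_i\cup J_i)\setminus K$. The two new routes are therefore separated, and the induction is complete.

For $\ell=N-1$, the two heads are disjoint paths from $\{u<1\}$ to $\{u>N-2\}$ with drop less than $3$. Erasing loops, we find in each an arc $\beta\in\cA$ with the same endpoints, whose points are visited in the same order. The running maximum of $u\circ\beta$ is within $3$ of $u\circ\beta$. It is also within $3$ of an increasing homeomorphism $[0,1]\to[0,N]$. We can thus reparametrize $\beta$ so that $|u(\beta(t))-Nt|<6$. Since $\beta\subset O$, it is uniformly close to $\alpha$ when $\epsilon$ is small and $N$ is large.
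\end{proof}

\begin{proof}[Proof of Theorem \ref{tA}]
Take $1<p<\dim_{AR}X$ and the balls of Proposition \ref{thick}. By Gromov's compactness theorem, along a subsequence the rescaled balls embed isometrically in one compact space and converge there to a compact subset $Z$ of a weak tangent. Hence $Z$ carries a $p$-thick measure.

The arcs form a $G_\delta$ subset of the path space of $Z$, so they admit a complete metric. Apply Lemma \ref{double} repeatedly. We get a binary tree of nested closed balls for this metric, centered at arcs of $\cA$ and with radii tending to zero, such that arcs from sibling balls are disjoint. The branches define a continuous family of disjoint arcs indexed by $\{0,1\}^{\mathbb N}$. This is an embedding of $\{0,1\}^{\mathbb N}\times[0,1]$ in $Z$.

If $X$ is quasiselfsimilar, the quasisymmetric embeddings of the rescaled balls in $X$ are equicontinuous, and so are their inverses. A subsequence converges to an embedding of $Z$ in $X$.
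\end{proof}

\section{The dimension of a Thurston map}\label{maps}

Let $f$ be as in Theorem \ref{tB}, and fix a visual metric $d$ with expansion factor $\Lambda>1$. The \emph{$n$-tiles} are the closures of the components of the complement of $f^{-n}(\mathcal C)$, for a fixed Jordan curve $\mathcal C\supset P$. We use the following facts from \cite{BM}:
\begin{itemize}
\item the $n$-tiles have diameter comparable to $\Lambda^{-n}$, and $f^n$ is injective on each of them;
\item a ball of radius $K\Lambda^{-n}$ meets at most $C(K)$ of the $n$-tiles;
\item $f^n$ is $C\Lambda^n$-Lipschitz.
\end{itemize}
In particular, a ball of radius $K\Lambda^{-n}$ contains at most $C(K)$ points of any fiber of $f^n$. It therefore meets boundedly many $(n+m)$-tiles lying over a given $m$-tile. So the restrictions of $f^n$ to balls of radius comparable to $\Lambda^{-n}$ are uniformly regular after rescaling. Proposition \ref{thick} now gives:

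\begin{lemma}\label{exist}
If $1<p<\dim_{AR}f$, then $S^2$ carries a $p$-thick measure, and its images under the iterates of $f$ are $p$-thick.
\end{lemma}

\subsection{The canonical splitting}\label{split}

The canonical obstruction $\Gamma$ consists of the curves whose hyperbolic length tends to zero along Thurston's iteration in Teichm\"uller space. If it is empty, then $f$ is combinatorially equivalent to a rational map \cite{DH,Pi}. In that case $f$ is conjugate to this map, and $d$ is quasisymmetric to the round metric \cite{BM}. Hence $\dim_{AR}f=2$, and $Q(f)=2$ by \cite{HP1}.

From now on we assume $\Gamma\neq\emptyset$. It is then an invariant and simple obstruction \cite{Pi,Se1,Se2}, which means:
\begin{itemize}
\item[(O1)] every essential component of $f^{-1}(\Gamma)$ is isotopic to a curve of $\Gamma$;
\item[(O2)] $T_2(\Gamma)v\geq v$ for some vector $v$ with positive entries.
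\end{itemize}
Let $\mathcal D_n$ be the set of essential components of $f^{-n}(\Gamma)$, and let $\mathcal D_n(c)$ consist of those isotopic to $c\in\Gamma$. Write $\deg\delta$ for the degree of $f^n$ on $\delta$. By (O1), the matrix associated with $f^n$ is $T_p(\Gamma)^n$. Hence $Q(\Gamma)\geq2$, and
\begin{equation}\label{sums}
\inf_n\sum_{\delta\in\mathcal D_n(c)}\frac1{\deg\delta}>0,
\qquad
\lim_{n}\sum_{\delta\in\mathcal D_n}(\deg\delta)^{1-p}=0\ \text{ if }p>Q(\Gamma).
\end{equation}

The \emph{pieces} are the closures of the components of $S^2\setminus\Gamma$. The closure of a component of $S^2\setminus f^{-1}(\Gamma)$ is of one of three kinds:
\begin{itemize}
\item it lies in a disc containing at most one point of $P$;
\item it lies in an annulus isotopic to a thin neighborhood of a curve of $\Gamma$;
\item it is isotopic to a piece from which some discs, each containing at most one point of $P$, have been removed.
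\end{itemize}
Each piece $\Sigma$ corresponds to exactly one component $\Sigma'$ of the third kind, called its \emph{core}. The rule $\Sigma\mapsto f(\Sigma')$ is a self-map of the finite set of pieces.

Suppose that $\Sigma$ is periodic, and cap its boundary curves by discs. The first return map extends to a branched covering of the resulting sphere. Its marked points are the points of $P\cap\Sigma$ and the centers of the caps.

\begin{theorem}[Selinger \cite{Se1,Se2}]\label{Sel}
Each first return map is a homeomorphism, or has an orbifold of signature $(2,2,2,2)$, or is combinatorially equivalent, relative to its marked points, to a rational map.
\end{theorem}

The last alternative incorporates Thurston's theorem for marked maps \cite{BCT}. Passing to an iterate changes neither the visual metrics nor $Q(\Gamma)$, and it preserves all the properties above. We may thus assume that every periodic piece is fixed.

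\begin{lemma}\label{small}
Let $\Sigma$ be a fixed piece. One can identify $\Sigma$ with a compact subset of $\mathbb C$ and find a rational map $g$ such that:
\begin{itemize}
\item[(i)] $g^{-1}(\Sigma)\subset\Sigma$ and $g^{-1}(\Sigma\setminus P)\subset\Sigma\setminus P$, and no iterate of $g$ has a critical value in $\Sigma\setminus P$;
\item[(ii)] there is a homeomorphism $h:g^{-1}(\Sigma)\to\Sigma'$ with $f\circ h=g$, joined to the inclusion by a homotopy in $S^2$ during which the points outside $P$ stay outside $P$.
\end{itemize}
\end{lemma}

\begin{proof}
The first return map sends centers of caps to centers of caps. A cycle of centers without a critical point would give a Levy cycle, and expanding maps have none \cite{HP1}. So the first return map has a periodic critical point. By Theorem \ref{Sel} it is equivalent to a rational map $g$, under which every center lands in a superattracting cycle.

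Choose small disjoint closed discs around the centers, containing no other marked point, whose union is mapped by $g$ into its interior. Place $\infty$ at a center, and identify $\Sigma$ with the complement of the open discs. The marked set is forward invariant and contains the critical values, so (i) holds.

The equivalence consists of two homeomorphisms from the capped sphere to $\widehat{\mathbb C}$, isotopic relative to the marked points, which intertwine the two maps. We may take the first one to extend our identification. The inverse of the second, followed by the isotopy carrying a subsurface of $\Sigma$ to $\Sigma'$, gives $h$. The isotopy between the two homeomorphisms keeps $g^{-1}(\Sigma)$ away from the centers, so it can be pushed radially off the caps. This yields the homotopy in (ii).
\end{proof}

\subsection{Lifting to the hyperbolic plane}\label{cover}

Give each point of $P$ three times its weight in the orbifold of $f$. The weights are finite, since there are no periodic critical points, and they are at least $6$. We obtain a compact hyperbolic orbifold with universal cover $\pi:\Hy\to S^2$. After an isotopy, the curves of $\Gamma$ are disjoint simple geodesics avoiding $P$.

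The components of $\pi^{-1}(\Gamma)$ are called \emph{lines}, and the components of the preimages of the pieces are called \emph{regions}. We write $|x-y|$ for the hyperbolic distance and $N_R$ for closed $R$-neighborhoods. By compactness, a connected subset of $\Hy$ whose projection is small enough has diameter at most $1$.

A \emph{branch} of $f^{-n}$ is a continuous map $B:\Hy\to\Hy$ with $f^n\pi B=\pi$. The weight of $f(z)$ is divisible by the product of the weight of $z$ and the local degree of $f$ at $z$. By the lifting property of orbifold covers, whenever $f^n(\pi y)=\pi x\notin P$ there is a branch with $B(x)=y$. It is a composition of $n$ branches of $f^{-1}$.

The map $\pi B$ sends each lifted $0$-tile into an $n$-tile. Hence
\begin{equation}\label{fine}
d(\pi Bx,\pi By)\leq C(r)\Lambda^{-n}\qquad\text{if }|x-y|\leq r.
\end{equation}
For large $n$, therefore, $B$ maps segments of length $2$ to sets of diameter at most $1$. Replacing $f$ by a further iterate, we may assume that every branch $A$ of $f^{-1}$ satisfies
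\begin{equation}\label{coarse}
|Ax-Ay|\leq\tfrac12|x-y|+1.
\end{equation}
Then $|Bx-By|\leq2^{-n}|x-y|+2$ for every branch $B$ of $f^{-n}$.

Call points, lines and regions \emph{standard sets}. To a branch $A$ of $f^{-1}$ and a standard set $S$ we associate a standard set $A_\#S$ as follows.
\begin{itemize}
\item If $S$ is a point, or if $\pi A(S)$ is an inessential curve or lies in a component of the first kind, then $A_\#S$ is a point of $A(S)$.
\item If $\pi A(S)$ is an essential curve or lies in a component of the second kind, then $A(S)$ stays close to a line, and $A_\#S$ is this line.
\item If $S$ is a region and $\pi A(S)$ lies in the core of a piece $\Sigma$, lift a fixed homotopy that moves the core into $\Sigma$. It moves $A(S)$ into a region over $\Sigma$, and $A_\#S$ is this region. For a fixed piece we use the homotopy of Lemma \ref{small}.
\end{itemize}
Only finitely many curves, components and homotopies in $S^2$ are involved. So $A(S)\subset N_{C_0}(A_\#S)$ for a constant $C_0$. With $R=2C_0+2$, inequality \eqref{coarse} gives
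\begin{equation}\label{inv}
A(N_R(S))\subset N_R(A_\#S).
\end{equation}
If $B=A_0\cdots A_{n-1}$ is a composition of branches of $f^{-1}$, we put $B_\#=(A_0)_\#\cdots(A_{n-1})_\#$.

\begin{lemma}\label{curves}
Let $\ell$ be a line, let $B$ be a branch of $f^{-n}$, and let $\delta=\pi B(\ell)$. Then $\delta$ is essential if and only if $B_\#\ell$ is a line. In that case the lift $B(\ell)$ of $\delta$ lies in $N_R(B_\#\ell)$ and joins the two ends of $B_\#\ell$. Moreover, the subarcs of $B(\ell)$ on which $\pi$ is injective have diameter at most a constant $R'$.
\end{lemma}

\begin{proof}
The curve $\delta$ is essential exactly when its lift $B(\ell)$ is unbounded. If $B_\#\ell$ is a point, then $B(\ell)$ is bounded by \eqref{inv}. If it is a line, then at each step the image of a line is at finite Hausdorff distance from the next line. By \eqref{coarse}, $B(\ell)$ is then at finite Hausdorff distance from $B_\#\ell$. In particular $B_\#\ell$ is the axis of the deck transformation associated with $\delta$. The inclusion follows from \eqref{inv}.

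Let $e_n$ be the largest diameter of a period of a lift of a curve in $\mathcal D_n$. Such a period is the image, under a branch of $f^{-1}$, of at most $\deg f$ consecutive periods of a lift of a curve in $\mathcal D_{n-1}$. These periods are translates of one another along a line, and they lie in its $R$-neighborhood. The translation length is the length of a curve of $\Gamma$. Their union thus has diameter at most $e_{n-1}+C$. So $e_n\leq(e_{n-1}+C)/2+1$, and $(e_n)$ is bounded.
\end{proof}

Let $\gamma$ be a nonconstant path avoiding $\bigcup_nf^{-n}(P)$. Choose lifts $\gamma_n$ of $f^n\gamma$ to $\Hy$, and branches $A_n$ of $f^{-1}$ with $A_n\gamma_{n+1}=\gamma_n$. By \eqref{fine},
\begin{equation}\label{grow}
\diam\gamma_n\to\infty.
\end{equation}
An \emph{itinerary} of $\gamma$ is a sequence of standard sets $S_n$ such that
$$\gamma_n\subset N_R(S_n)\quad\text{and}\quad S_n=(A_n)_\#S_{n+1}\qquad\text{for all }n\geq0.$$
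We call $\gamma$ \emph{long} if $\diam\gamma_0>D$. Here $D>2R$ is a constant, depending only on $f$ and the choices above, which is large enough for the proofs below.

\subsection{The key estimates}\label{key}

In this section $p>Q(\Gamma)$ and $\nu$ is a $p$-thick measure on $S^2$. By (T2), almost every path avoids the countable set $\bigcup_nf^{-n}(P)$.

Choose a finite set $F\subset S^2\setminus P$ with one point on each curve of $\Gamma$ and one point in the interior of each piece. Put $Y_n=f^{-n}(F)$. A curve $\delta\in\mathcal D_n$ contains exactly $\deg\delta$ points of $Y_n$. For a large constant $K$, say that a path \emph{visits} $y\in Y_n$ if it meets $B(y,K\Lambda^{-n})$, and let $\nu_n(y)$ be the probability of this event.

These balls have bounded overlap. Since $p>2$ we have $q<2$, and (T1) and (T2) give
\begin{equation}\label{energy}
\sum_{y\in Y_n}\nu_n(y)^q\leq C,\qquad\lim_n\sum_{y\in Y_n}\nu_n(y)^2=0.
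\end{equation}

\begin{lemma}[Thick paths do not cross $\Gamma$]\label{nocross}
For $\nu$-almost every $\gamma$, the lift $\gamma_0$ lies in $N_R(S)$ for some line or region $S$.
\end{lemma}

\begin{proof}
Suppose that $\gamma_0$ has points at distance greater than $R$ on both sides of a line $\ell$ over $c\in\Gamma$. By Lemma \ref{curves}, every $\delta\in\mathcal D_n(c)$ has a lift in $N_R(\ell)$ joining the ends of $\ell$. So $\gamma$ meets $\delta$, and by \eqref{fine} it visits a point of $Y_n\cap\delta$.

Let $m$ be the measure of the set of paths that meet every curve of $\bigcup_n\mathcal D_n(c)$. Then $m\leq\sum_{y\in Y_n\cap\delta}\nu_n(y)$ for each $\delta\in\mathcal D_n(c)$. The curves are disjoint, so the Cauchy--Schwarz inequality gives
$$m^2\sum_{\delta\in\mathcal D_n(c)}\frac1{\deg\delta}\leq\sum_{y\in Y_n}\nu_n(y)^2.$$
By \eqref{sums} and \eqref{energy}, $m=0$.

Thus, almost surely, each line has at most one side containing a point of $\gamma_0$ at distance greater than $R$ from it. If some line has no such side, we are done. Otherwise let each line point to that side. Start in any region, and repeatedly cross a boundary line that points out of the current region. Only finitely many lines separate the initial region from a point of $\gamma_0$, so we stop in some region $S$. All the boundary lines of $S$ point inwards, and hence $\gamma_0\subset N_R(S)$.
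\end{proof}

\begin{lemma}[Thick paths do not follow $\Gamma$]\label{nowind}
The long paths that have an itinerary consisting of lines form a $\nu$-null set.
\end{lemma}

\begin{proof}
Let $\gamma$ be such a path, fix $n$, and put $B=A_0\cdots A_{n-1}$. By Lemma \ref{curves}, $\delta=\pi B(S_n)$ belongs to $\mathcal D_n$.

The orthogonal projection of $\gamma_n$ to $S_n$ is a segment $I$ at Hausdorff distance at most $R$ from $\gamma_n$. So $B(I)$ is at Hausdorff distance at most $R+2$ from $\gamma_0$. If $D>R'+2R+4$, then $\diam B(I)>R'$, and $\pi B(I)$ is all of $\delta$. By \eqref{fine}, $\gamma$ visits \emph{every} point of $Y_n\cap\delta$.

For $\delta\in\mathcal D_n$, let $m_\delta$ be the probability of visiting every point of $Y_n\cap\delta$. By \eqref{energy}, $\sum_\delta m_\delta^q\deg\delta\leq C$. H\"older's inequality bounds the outer measure of the set in the statement by
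$$\sum_{\delta\in\mathcal D_n}m_\delta\leq C\Big(\sum_{\delta\in\mathcal D_n}(\deg\delta)^{1-p}\Big)^{1/p}.$$
This tends to zero by \eqref{sums}.
\end{proof}

\begin{proposition}[Thick paths do not stay in a piece]\label{nopiece}
Let $\Sigma$ be a fixed piece. The long paths that have an itinerary consisting of regions over $\Sigma$ form a $\nu$-null set.
\end{proposition}

\begin{proof}
Let $g$ and $h$ be as in Lemma \ref{small}, and let $b$ be the point of $F$ in the interior of $\Sigma$. We transfer a length--area estimate from $g$ to $f$.

\medskip
\noindent$\bullet$ \emph{Step 1: comparing the preimages of $f$ and $g$.}
For $z\in g^{-n}(\Sigma\setminus P)$ we define inductively a path $t_n(z)$ in $S^2\setminus P$, from $z$ to a point $h_n(z)$. The path $t_0(z)$ is constant. The path $t_n(z)$ is the track of $z$ under the homotopy from the inclusion to $h$, followed by the $f$-lift of $t_{n-1}(gz)$ that starts at $h(z)$.

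Then $f\circ h_n=h_{n-1}\circ g$, so $f^n\circ h_n=g^n$. The map $h_n$ is injective. Indeed, if $h_n(z)=h_n(z')$, then $gz=gz'$ by induction. Uniqueness of lifts gives $h(z)=h(z')$, and so $z=z'$.

Let $(S_k)$ be an itinerary as in the statement, and write $S_k^\circ=S_k\setminus\pi^{-1}(P)$. For $x\in S_{k+1}^\circ$, the point $\pi A_kx$ lies in the core, so it equals $h(z)$ for a unique $z$. Lift the track of $z$ backwards from $A_kx$. By the definition of $(A_k)_\#$, it ends at a point $A_k'x\in S_k^\circ$. The map $A_k'$ is continuous, it satisfies $g\pi A_k'=\pi$, and $|A_k'x-A_kx|\leq C$.

Put $B=A_0\cdots A_{n-1}$ and $B'=A_0'\cdots A_{n-1}'$. By induction, the lift of $t_n(\pi B'x)$ that starts at $B'x$ ends at $Bx$. Using also \eqref{coarse}, we obtain for all $x\in S_n^\circ$
\begin{equation}\label{shadow}
g^n\pi B'x=\pi x,\qquad h_n(\pi B'x)=\pi Bx,\qquad|B'x-Bx|\leq C,
\end{equation}
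where $C$ does not depend on $n$.

\medskip
\noindent$\bullet$ \emph{Step 2: the area estimate.}
Every point within distance $R$ of a region $S$ over $\Sigma$ is within a bounded distance $C_1$ of $S\cap\pi^{-1}(b)$. Up to deck transformations, there are finitely many pairs of points in such a set $S\cap\pi^{-1}(b)$ at distance at most $2C_1+1$. Join each pair by a path in the interior of $S$ that avoids $\pi^{-1}(P)$. These paths project to a finite set $\mathcal E$ of loops at $b$.

For $z\in g^{-n}(b)$, let $w(z)$ be the largest Euclidean diameter of a $g^n$-lift, starting at $z$, of a loop of $\mathcal E$. We claim that
\begin{equation}\label{area}
\sum_{z\in g^{-n}(b)}w(z)^2\leq C.
\end{equation}
Cut each loop into finitely many subpaths $\sigma$, each contained in an open disc $U\subset\Sigma\setminus P$. The inverse branches $\psi$ of $g^n$ on $U$ are univalent and have disjoint images in $\Sigma$. By the mean value inequality for $|\psi'|^2$, we have $(\diam\psi(\sigma))^2\leq C\operatorname{area}\psi(U)$. For a given loop and subpath, distinct points $z$ use distinct branches. Summing gives \eqref{area}.

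Define $\rho_n$ on $Y_n$ by $\rho_n(h_n(z))=w(z)$ for $z\in g^{-n}(b)$, and by $0$ elsewhere. This function does not depend on any path or itinerary.

\medskip
\noindent$\bullet$ \emph{Step 3: the length estimate.}
Let $\gamma$ be a path as in the statement. Choose two times at which the points of $\gamma_0$ are at distance greater than $D$. Follow $\gamma_n$ between these times in steps of length at most $1$. We find points $y_0,\dots,y_m\in S_n\cap\pi^{-1}(b)$, each within $C_1$ of $\gamma_n$, such that
$$|y_i-y_{i+1}|\leq2C_1+1\qquad\text{and}\qquad|By_0-By_m|\geq D-2C_1-4.$$
Join consecutive points by lifts of loops of $\mathcal E$, and call the resulting path $\sigma\subset S_n^\circ$.

By \eqref{shadow}, $\diam B'\sigma>1$ if $D$ is large. So the path $\tau=\pi B'\sigma$ in $\Sigma$ has Euclidean diameter at least a constant $c>0$. It is a concatenation of $g^n$-lifts of loops of $\mathcal E$, starting at the points $z_i=\pi B'y_i$. The closed discs of center $z_i$ and radius $w(z_i)$ cover the connected set $\tau$. Hence the sum of $w$ over the distinct points $z_i$ is at least $c/2$.

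By \eqref{shadow} and \eqref{fine}, $\gamma$ visits each of the points $h_n(z_i)=\pi By_i$. The sum of $\rho_n$ over the points visited by $\gamma$ is therefore at least $c/2$. By Markov's inequality and \eqref{area}, the outer measure of the set in the statement is at most
$$\frac2c\sum_{y\in Y_n}\rho_n(y)\nu_n(y)\leq C\Big(\sum_{y\in Y_n}\nu_n(y)^2\Big)^{1/2}.$$
This tends to zero by \eqref{energy}.
\end{proof}

\subsection{Proof of Theorem \ref{tB}}\label{proof}

The case $\Gamma=\emptyset$ was treated in Section \ref{split}. In the remaining case, $Q(\Gamma)\leq Q(f)\leq\dim_{AR}f$ by \cite{HP1}. Suppose for a contradiction that $Q(\Gamma)<p<\dim_{AR}f$ for some $p$. Let $\nu$ be the $p$-thick measure given by Lemma \ref{exist}.

Apply the three results of Section \ref{key} to all the measures $f^k_*\nu$. We find a nonconstant path $\gamma$, avoiding $\bigcup_nf^{-n}(P)$, with two properties:
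\begin{itemize}
\item[(a)] every $\gamma_n$ lies in the $R$-neighborhood of a line or a region;
\item[(b)] no path $f^k\gamma$ is long and has an itinerary consisting of lines, or of regions over a fixed piece.
\end{itemize}

By \eqref{grow} there is $k_0$ such that $\diam\gamma_k>D$ for all $k\geq k_0$. For $n\geq k_0$, start from a set $S_{n,n}$ given by (a), and put $S_{k,n}=(A_k)_\#S_{k+1,n}$ for $k_0\leq k<n$. By \eqref{inv}, $\gamma_k\subset N_R(S_{k,n})$. Since $D>2R$, none of these sets is a point.

For each $k$, only finitely many lines and regions come within distance $R$ of $\gamma_k$. A diagonal argument then yields an itinerary $(S_k)_{k\geq k_0}$ of $f^{k_0}\gamma$ consisting of lines and regions.

If $S_{k+1}$ is a line, then so is $S_k$. Hence either all the $S_k$ are lines, or they are all regions from some index on. In the second case the piece $\Sigma_k=\pi(S_k)$ satisfies $f(\Sigma_k')=\Sigma_{k+1}$. So the sequence $(\Sigma_k)$ is eventually periodic, and therefore eventually equal to a fixed piece. Both cases contradict (b). Thus $\dim_{AR}f=Q(\Gamma)=Q(f)$. \qed

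\subsection{A simple example}\label{example}

Let $3\leq m<n$. Glue two squares along their boundaries to form a pillow. Divide each face into $n$ rows and $m$ columns, and map the rectangles onto the two faces in checkerboard fashion. Next, slit open some horizontal edges that lie, together with their endpoints, in the interior of a face. Into each slit insert a flap, that is, a copy of the pillow slit along one side.

This subdivision rule is realized by an expanding Thurston map $f$ \cite{BM}. Its postcritical set consists of the four corners, and it has no periodic critical points. Its orbifold is hyperbolic if there is at least one flap.

The horizontal curve $c$ around the pillow has $n$ essential preimages, each isotopic to $c$ and of degree $m$. Its preimages in the flaps are inessential. Hence $\lambda_p(\{c\})=nm^{1-p}$. Since $\lambda_2(\{c\})>1$, the canonical obstruction is $\{c\}$. Theorem \ref{tB} gives
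$$\dim_{AR}f=1+\frac{\log n}{\log m},$$
whatever the number and the positions of the flaps.

\end{document}
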